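# Free algebras of modular forms on complex balls: the maximal dimension is seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang and Williams conjectured that an algebra of modular forms on U(n,1) is never free for n > 5. We disprove this: the algebras for U(6,1; ℤ[ω]) and U(7,1; ℤ[ω]) are polynomial rings. We then prove that 7 is the sharp bound for all arithmetic lattices, cocompact or not, and that every example with n ≥ 6 is contained in one of these two groups. As an application, the two moduli spaces of K3 surfaces left open by Ma, Ohashi and Taki are rational.

## 1. Introduction

Let $n\ge2$. Give $\mathbb C^{n+1}$ the form $h(z,w)=-z_0\bar w_0+z_1\bar w_1+\dots+z_n\bar w_n$, and put $\mathcal C_n=\{z:h(z,z)<0\}$. An *arithmetic lattice* is a discrete subgroup $\Gamma\subset \mathrm U(n,1)$ whose image in $\mathrm{PU}(n,1)$ is arithmetic. A *modular form of weight* $k\in\mathbb Z$ is a $\Gamma$-invariant holomorphic function on $\mathcal C_n$ with $f(tz)=t^{-k}f(z)$. These forms make up a graded algebra $M(\Gamma)$, called *free* if it is a polynomial ring.

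Finding the free algebras of automorphic forms is the analogue, advocated by Vinberg [V], of the Chevalley–Shephard–Todd theorem. Among irreducible symmetric domains they can occur only on balls and on domains of type IV. For noncompact quotients of type IV, Vinberg and Shvartsman [VS] proved that the dimension is at most 10. This bound is attained [HU, V]. Clingher, Malmendier and Williams [CMW] study the K3 families behind these extremal examples and their restrictions to five-dimensional balls. We determine the extremal dimension for balls.

### Previous results

- Wang and Williams [WW] constructed more than forty free algebras on balls, in dimensions up to 5. They conjectured that **$M(\Gamma)$ is never free for $n>5$** [WW, Conjecture 8.1].
- Maeda and Ohara [MO] treated imaginary quadratic fields of odd discriminant. They proved non-freeness for $n>99$, or $n>154$ over $\mathbb Q(\sqrt{-3})$. They also proved that, for these fields and $n>2$, only finitely many Hermitian lattices up to scaling give free algebras.
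- Stuken [St] treated the full unitary group of $\operatorname{diag}(1,\dots,1,-1)$ over certain fields. Over $\mathbb Q(\sqrt{-3})$ she showed that its algebra can be free only for $n\le7$.

### New results

Let $\mathcal E=\mathbb Z[\omega]$ with $\omega=e^{2\pi i/3}$, and let $\theta=\sqrt{-3}$. Put $I_n=(\mathcal E^{n+1},h)$ and $\Gamma_n=\mathrm U(I_n)$.

**Theorem A.** *The algebras $M(\Gamma_5)$, $M(\Gamma_6)$ and $M(\Gamma_7)$ are free, with generators of the following weights.*

| $n$ | weights | Baily–Borel compactification |
|---|---|---|
| 5 | 6, 12, 18, 18, 24, 30 | $\mathbb P(1,2,3,3,4,5)$ |
| 6 | 6, 12, 12, 18, 18, 24, 30 | $\mathbb P(1,2,2,3,3,4,5)$ |
| 7 | 6, 6, 12, 12, 18, 18, 24, 30 | $\mathbb P(1,1,2,2,3,3,4,5)$ |

*In particular, the Wang–Williams conjecture is false.*

**Theorem B.** *Let $\Gamma\subset\mathrm U(n,1)$ be any arithmetic lattice such that $M(\Gamma)$ is free. Then $n\le7$. If $n=6$ or $7$, then $\Gamma$ is conjugate to a finite-index subgroup of $\Gamma_n$.*

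Thus the conjecture has exactly two maximal counterexamples up to conjugacy.

**Corollary C.** *Over all $n\ge2$, only finitely many conjugacy classes of arithmetic lattices in $\mathrm U(n,1)$ have a free algebra of modular forms.*

K3 surfaces with a non-symplectic symmetry of order 3 form 24 moduli spaces $\mathcal M_{r,a}$. Ma, Ohashi and Taki proved that they are rational, possibly except $\mathcal M_{8,7}$ and $\mathcal M_{10,6}$ [MOT, Theorem 1.1].

**Corollary D.** *The spaces $\mathcal M_{8,7}$ and $\mathcal M_{10,6}$ are rational. Hence all 24 are.*

We do not treat non-arithmetic lattices or fractional weights, and we do not list all subgroups of $\Gamma_6$ and $\Gamma_7$ with free algebras.

### Method

In Vinberg's ten-dimensional example, one generator is the square of Borcherds' Enriques form, a product of singular weight [CMW]. Here a level-three product of singular weight plays this role. We restrict it to balls, in the manner of Allcock and Freitag [AF]. It cuts out the quotient for $\Gamma_{n-1}$ inside the quotient for $\Gamma_n$. A Lefschetz-type argument, in the style of Grothendieck and Mori [Mo], then extends all modular forms from this divisor. The remaining generators need not be constructed explicitly.

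For Theorem B, freeness forces the normalized covolume to be the reciprocal of an integer. Large primes in the numerators of $L$-values prevent this. Prasad and Yeung [PY] used the same obstruction for fake projective spaces.

## 2. Preliminaries

By Baily–Borel [BB], $M(\Gamma)$ is a finitely generated normal domain of dimension $n+1$, and
$$\operatorname{Spec}M(\Gamma)=(\Gamma\backslash\mathcal C_n)\sqcup B,\qquad \dim B\le1. \tag{1}$$
The closed set $B$ consists of the vertex and one $\mathbb C^*$-orbit for each cusp.

A *reflection* is a nontrivial element of finite order in $\mathrm U(n,1)$ that fixes pointwise a hyperplane meeting $\mathcal C_n$. This hyperplane is its *mirror*. Put $\operatorname{vol}(\Gamma)=|\chi(\Gamma)|/(n+1)$, where $\chi$ is the rational Euler characteristic of the group.

**Lemma 2.1.** *If $M(\Gamma)$ is free with weights $k_0,\dots,k_n$, then $\Gamma$ is generated by reflections and $\operatorname{vol}(\Gamma)=1/(k_0\cdots k_n)$.*

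*Proof.* Both facts are standard. By (1), $\Gamma\backslash\mathcal C_n$ is smooth and simply connected. Smoothness and the Chevalley–Shephard–Todd theorem show that every point stabilizer is generated by reflections. Let $\Gamma'$ be the subgroup generated by all reflections. Then $\Gamma'\backslash\mathcal C_n\to\Gamma\backslash\mathcal C_n$ is a connected unramified covering, so $\Gamma'=\Gamma$.

The Hilbert series $H_\Gamma$ of $M(\Gamma)$ satisfies $\lim_{t\to1}(1-t)^{n+1}H_\Gamma(t)=\operatorname{vol}(\Gamma)$. For neat groups this is Hirzebruch–Mumford proportionality [Mu]. In general, both sides are multiplied by the index on passing to a neat normal subgroup, since $\Gamma$ acts faithfully on $\mathcal C_n$. For a free algebra the limit is $1/\prod k_i$. ∎

## 3. A tower of Borcherds products

A *short root* of $I_n$ is a vector $r$ with $h(r,r)=1$, and $r^\perp$ is a *short mirror*. We regard $I_{n-1}$ as the orthogonal complement of the last basis vector $e_n$. Then $\Gamma_{n-1}$ is the stabilizer of $e_n$ in $\Gamma_n$.

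**Proposition 3.1.** *For $4\le n\le7$ there is a holomorphic form $\Phi_n$ on $\mathcal C_n$ of weight $6(8-n)$ that transforms under $\Gamma_n$ by a character $\nu_n$ of finite order. It vanishes to order exactly 6 on each short mirror and nowhere else. The character $\nu_n$ is trivial on reflections.*

*Proof.* Let $K$ be $I_7$ viewed as a $\mathbb Z$-lattice, with $Q(x)=h(x,x)$ and $(x,y)=2\operatorname{Re}h(x,y)$. It is even of signature $(14,2)$, with dual $K'=\theta^{-1}K$. We use the weight-6 product on $K$, which appears in Scheithauer's classification [Sch]. We recall its construction because we need the exact multiplicities.

Write $\mathbf e(x)=e^{2\pi ix}$. The Weil representation of $K(-1)$ on $\mathbb C[K'/K]$ is given by
$$\rho(T)\mathfrak e_\gamma=\mathbf e(-Q(\gamma))\mathfrak e_\gamma,\qquad \rho(S)\mathfrak e_\gamma=-\tfrac1{81}\sum_\delta \mathbf e((\gamma,\delta))\mathfrak e_\delta .$$
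On $K'/K\cong\mathbb F_3^8$ we have $Q=(-x_0^2+x_1^2+\dots+x_7^2)/3$, so $\sum_\gamma\mathbf e(\pm Q(\gamma))=-81$. For $k$ mod 3 put $v_k=\sum_\gamma\mathbf e(kQ(\gamma))\mathfrak e_\gamma$. Then $\rho(T)v_k=v_{k-1}$, and completing the square gives
$$\rho(S)\mathfrak e_0=-v_0/81,\qquad \rho(S)v_0=-81\mathfrak e_0,\qquad \rho(S)v_{\pm1}=v_{\mp1}.$$

Let $g(\tau)=\eta(\tau)^{-6}\eta(3\tau)^{-6}=q^{-1}+6+\cdots$, a form of weight $-6$ for $\Gamma_0(3)$. Put $g_k(\tau)=g((\tau+k)/3)$. The transformation law of $\eta$ gives
$$g(-1/\tau)=-27\tau^{-6}g_0(\tau),\quad g_0(-1/\tau)=-\tfrac1{27}\tau^{-6}g(\tau),\quad g_{\pm1}(-1/\tau)=\tau^{-6}g_{\mp1}(\tau).$$
Hence $\mathbf f=g\,\mathfrak e_0+\frac13\sum_kg_kv_k$ is modular of weight $-6$ for $\rho$. It is $\mathrm O(K)$-invariant and has integer coefficients. Its constant coefficient at $\mathfrak e_0$ is 12, and its principal part is
$$q^{-1}\mathfrak e_0+q^{-1/3}\sum_{Q(\gamma)\equiv1/3}\mathfrak e_\gamma .$$

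By [Bo, Theorem 13.3], $\mathbf f$ lifts to a holomorphic form $\Psi$ of weight 6 for $\mathrm O^+(K)$, with a character. The character has finite order because $\mathrm O^+(K)$ has finite abelianization. The divisor of $\Psi$ is $\sum\lambda^\perp$, summed up to sign over the $\lambda\in K$ with $Q(\lambda)=1$ and the $\lambda\in K'$ with $Q(\lambda)=1/3$. These are exactly the vectors $r$ and $r/\theta$ with $r$ a short root.

There is a $\Gamma_7$-equivariant linear map $\iota:\mathbb C^8\to K\otimes_{\mathbb Z}\mathbb C$ with $(\iota z,x)=h(z,x)$ for $x\in K$. It identifies $\mathbb C^8$ with an isotropic eigenspace of $\omega$, and it sends $\mathcal C_7$ into the cone over the type IV domain. Put $\Phi_7=\Psi\circ\iota$. Each short mirror belongs to six short roots, hence to six pairs $\pm\lambda$. So $\Phi_7$ has the stated divisor.

Now define $\Phi_{n-1}=(\Phi_n/z_n^6)|_{z_n=0}$. Each step raises the weight by 6. To find the divisor, we use the following observation:

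$(*)$ *Two non-proportional short roots orthogonal to the same $z\in\mathcal C_n$ are orthogonal to each other.*

Indeed, $z^\perp$ is positive definite, so their product is an element of $\mathcal E$ of absolute value less than 1. Thus the other short mirrors that meet $\mathcal C_{n-1}$ are exactly those of the short roots of $I_{n-1}$. So $\Phi_{n-1}$ has the stated divisor.

Finally, a reflection in $\Gamma_n$ has determinant $\varepsilon\in\mathcal E^\times=\mu_6$. The form $\Phi_n$ vanishes to order $a\in\{0,6\}$ on its mirror, so $\nu_n$ takes the value $\varepsilon^a=1$ on it. ∎

## 4. Proof of Theorem A

### The starting point

Freeness for $n=4$ is known [WW, Theorem 5.19]. We include a derivation to fix the weights.

**Lemma 4.1.** *$M(\Gamma_4)$ is free with weights $6,12,18,24,30$.*

*Proof.* Allcock, Carlson and Toledo [ACT] identify $X=\operatorname{Proj}M(\Gamma_4)$ with the GIT moduli space of cubic surfaces. The short mirrors map onto the discriminant divisor, away from the cusp. By the classical theorem of Clebsch and Salmon, $X=\mathbb P(1,2,3,4,5)$, with coordinates the invariants of degrees $8,16,24,32,40$. The discriminant is irreducible of degree 32, so its class is $\mathcal O(4)$.

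Since $\Gamma_4$ contains the scalars $\mu_6$, all weights are divisible by 6. Suppose that an element of $\Gamma_4$ fixes a divisor of the ball pointwise. It acts on the corresponding linear hyperplane by a scalar. This eigenvalue has multiplicity at least 4, so it lies in $\mathcal E^\times$. Therefore the sixth power of the tautological line bundle descends to $X$ outside codimension two. Its class in $\operatorname{Cl}(X)=\mathbb Z$ is some $\mathcal O(t)$, and the forms of weight $6m$ are $H^0(X,\mathcal O(mt))$.

Let $a$ be the order of $\nu_4$. The quotient map is ramified to order 6 along the short mirrors. So $\Phi_4^a$ is a section of $\mathcal O(4at)$ whose divisor is $a$ times the discriminant. Hence $t=1$. ∎

### The divisor of $\Phi_n$

**Proposition 4.2.** *Let $5\le n\le7$, and suppose that $\Gamma_{n-1}$ is generated by reflections. Then $\nu_n=1$, and the natural morphism identifies $\Gamma_{n-1}\backslash\mathcal C_{n-1}$ with the closed subscheme of $\Gamma_n\backslash\mathcal C_n$ defined by $\Phi_n$.*

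*Proof.* Put $\Gamma=\ker\nu_n$. It contains all reflections of $\Gamma_n$, and so it contains $\Gamma_{n-1}$. Let $Y\subset\Gamma\backslash\mathcal C_n$ be the subscheme defined by $\Phi_n\in M(\Gamma)$. For a short root $r$ with stabilizer $\Gamma_r\subset\Gamma$, consider
$$j_r:\ \Gamma_r\backslash(r^\perp\cap\mathcal C_n)\longrightarrow Y .$$

*Step 1: $j_r$ is a local isomorphism.* Let $z\in r^\perp\cap\mathcal C_n$. Let $r_1,\dots,r_s=r$ represent the short roots orthogonal to $z$, up to units. By $(*)$ they are orthonormal, so they span an orthogonal direct summand of $I_n$. Let $W$ be their complex span.

The monomial group $G=\mu_6\wr S_s$ acts on $W$, and trivially on $W^\perp$. It preserves $I_n$ and is generated by reflections, so it lies in the stabilizer $\Gamma_z$. Every element of $\Gamma_z$ permutes the $r_i$ up to units. Hence $\Gamma_z=G\times H$, where $H$ acts trivially on $W$.

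Put $t_i=h(\,\cdot\,,r_i)$, and let $\sigma_1,\dots,\sigma_s$ be the elementary symmetric functions of $t_1^6,\dots,t_s^6$. Near the image of $z$, the quotient $\Gamma\backslash\mathcal C_n$ is $\mathbb C^s\times(W^\perp/H)$, with coordinates $\sigma_i$ on the first factor. By Proposition 3.1, $\Phi_n$ is a unit times $\sigma_s$. Thus $Y$ is locally $\mathbb C^{s-1}\times(W^\perp/H)$.

On $t_s=0$, the functions $\sigma_1,\dots,\sigma_{s-1}$ restrict to the basic invariants of $\mu_6\wr S_{s-1}$. So this germ of $Y$ is the quotient of the germ $(r^\perp,z)$ by $(\mu_6\wr S_{s-1})\times H=\Gamma_z\cap\Gamma_r$, as required.

*Step 2: $j_r$ is injective.* Suppose that $z$ and $\gamma z$ lie in $r^\perp$, with $\gamma\in\Gamma$. The group $G$ is transitive on the short roots orthogonal to $z$. So some $g\in G$ has $gr=\gamma^{-1}r$. Then $\gamma g\in\Gamma_r$ and $\gamma gz=\gamma z$.

The same transitivity shows that the images of $j_r$ and $j_{r'}$ meet only if $r'\in\Gamma r$. So $Y$ is a disjoint union of nonempty open sets, one for each $\Gamma$-orbit of short roots.

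*Step 3: $Y$ is connected.* Let $\bar Y$ be the zero set of $\Phi_n$ in $X=\operatorname{Proj}M(\Gamma)$. A general very ample divisor $T\subset X$ is irreducible of dimension at least 2, and it misses the finitely many cusps. The set $T\cap\bar Y$ supports an ample divisor on $T$, so it is connected. Every irreducible component of $\bar Y$ meets $T$ and stays connected when the cusps are removed. Hence $\bar Y$ minus the cusps is connected, and so is the punctured cone $Y$ over it.

It follows that $\Gamma$ is transitive on short roots. It also contains $\Gamma_{n-1}$, the stabilizer of $e_n$ in $\Gamma_n$. Hence $\Gamma=\Gamma_n$. The map $j_{e_n}$ is algebraic, since it is induced by restriction of modular forms. It is an analytic isomorphism, and therefore an isomorphism of schemes. ∎

### Extending modular forms

**Lemma 4.3.** *Let $R=\bigoplus_{k\ge0}R_k$ be a finitely generated normal domain of dimension $n+1\ge5$, with $R_0=\mathbb C$. Let $B\subset\operatorname{Spec}R$ be a closed cone of dimension at most 1, with complement $U$. Let $\Phi\in R$ be nonzero and homogeneous of positive degree. Suppose that the subscheme $Y\subset U$ defined by $\Phi$ is isomorphic to $\mathbb A^n\smallsetminus B'$, with $B'$ closed of dimension at most 1. Then $R/\Phi R\cong H^0(Y,\mathcal O)$.*

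*Proof.* Normality gives $H^0(U,\mathcal O)=R$. Hence there is an exact sequence
$$0\to R\xrightarrow{\Phi}R\to H^0(Y,\mathcal O)\to H^1(U,\mathcal O)\xrightarrow{\Phi}H^1(U,\mathcal O)\to H^1(Y,\mathcal O).$$
The last group is $H^2_{B'}(\mathbb A^n,\mathcal O)$. It vanishes because $B'$ has codimension at least 3. So $\Phi$ acts surjectively on the graded module $H^1(U,\mathcal O)=H^2_I(R)$, where $I$ is the ideal of $B$.

By Grothendieck's finiteness theorem [BS, Theorem 9.5.2], $H^2_I(R)$ is finitely generated provided that
$$\operatorname{depth}R_{\mathfrak p}+\operatorname{ht}\big((I+\mathfrak p)/\mathfrak p\big)\ge3\quad\text{for all primes }\mathfrak p\not\supset I.$$
If $\operatorname{ht}\mathfrak p\ge2$, the first term is at least 2 by normality and the second is at least 1. If $\operatorname{ht}\mathfrak p\le1$, the first term is $\operatorname{ht}\mathfrak p$ and the second is at least $n-\operatorname{ht}\mathfrak p$. So the condition holds. The graded Nakayama lemma now gives $H^1(U,\mathcal O)=0$. ∎

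*Proof of Theorem A.* Let $5\le n\le7$ and assume that $M(\Gamma_{n-1})$ is free. By Lemma 2.1, Proposition 4.2 applies. By (1) and Lemma 4.3, restriction gives an isomorphism
$$M(\Gamma_n)/(\Phi_n)\cong M(\Gamma_{n-1}).$$
By induction on the weight, $M(\Gamma_n)$ is generated by $\Phi_n$ and homogeneous lifts of the $n$ generators of $M(\Gamma_{n-1})$. It has dimension $n+1$, so it is free. Starting from Lemma 4.1, we successively adjoin generators of weights 18, 12 and 6. ∎

## 5. The upper bound

From now on $\Gamma$ is an arithmetic lattice with $M(\Gamma)$ free, and $N=n+1$.

**Lemma 5.1.** *There are a CM field $E$ with maximal real subfield $F$, a Hermitian space $V$ over $E$, and an $\mathcal O_E$-lattice $L\subset V$ such that $\Gamma$ has finite index in $\mathrm U(L)$. Here $V$ has signature $(n,1)$ at one real place of $F$ and is definite at the others. Moreover, $\det\Gamma$ lies in the group $\mu(E)$ of roots of unity of $E$.*

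*Proof.* By the classification of arithmetic lattices in $\mathrm{PU}(n,1)$, the image of $\Gamma$ comes from a central simple algebra $A$ of degree $N$ over a CM field $E$, with an involution of the second kind. An arithmetic subgroup of an adjoint group consists of rational points. So each element of $\Gamma$ has a nonzero scalar multiple in $A\subset M_N(\mathbb C)$.

Let $s\in\Gamma$ be a reflection with determinant $\varepsilon$, and let $\alpha s\in A$ with $\alpha\ne0$. The reduced characteristic polynomial $(x-\alpha)^n(x-\alpha\varepsilon)$ lies in $E[x]$. Since $n\ge2$, we get $\alpha,\varepsilon\in E$, and so $s\in A$. The element $s-1$ has reduced rank one, so $A=\operatorname{End}_E(V)$ is split.

Since reflections generate $\Gamma$, we have $\Gamma\subset\mathrm U(V)$ and $\det\Gamma\subset\mu(E)$. Then $\Gamma\cap\mathrm{SU}(V)$ is arithmetic and has finite index in $\Gamma$. Hence $\Gamma$ preserves a lattice. ∎

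### The volume formula

Let $d=[F:\mathbb Q]$ and $w=|\mu(E)|$. Let $D_E$ and $D_F$ be the absolute discriminants. For even $j$ put $Z_j=\zeta_F$ and $\Delta_j=D_F$. For odd $j$ put $Z_j=\zeta_E/\zeta_F$ and $\Delta_j=D_E/D_F$. With $\gamma_j=(j-1)!/(2\pi)^j$, the functional equation gives
$$\ell_j:=2^{-d}|Z_j(1-j)|=\Delta_j^{\,j-1/2}\,\gamma_j^{\,d}\,Z_j(j). \tag{2}$$
Define the rational number
$$R_N=w^{-1}\ell_2\ell_3\cdots\ell_N .$$

For each finite place $v$ of $F$, choose a parahoric subgroup $P_v\supset\mathrm{SU}(L_v)$ of $\mathrm{SU}(V_v)$. Put $\Lambda=\mathrm{SU}(V)\cap\prod P_v$. Prasad's formula ([P, Theorem 3.7] and [BP, 4.2]) reads
$$\operatorname{vol}(\Lambda)=\ell_2\cdots\ell_N\prod_ve_v .$$
For odd $N$ it is written in this form in [PY, 2.8]. The factor $e_v$, called $e'(P_v)$ there, is the prime-to-$q$ part of $|\mathcal M(\mathbb F_q)|/|\mathsf M(\mathbb F_q)|$. Here $\mathbb F_q$ is the residue field and $\mathsf M$ is the reductive quotient of $P_v$. The group $\mathcal M$ is $\mathrm{SL}_N$, $\mathrm{SU}_N$ or $\mathrm{Sp}_{2\lfloor N/2\rfloor}$ according as $v$ is split, inert or ramified.

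The table below covers all maximal parahorics [T], with $\mathsf M$ given up to isogeny. The brackets are Gaussian binomial coefficients.

| $v$ | $\mathsf M$ | $e_v$ |
|---|---|---|
| split | $\mathrm{SL}_N$ | $1$ |
| inert | $\mathrm S(\mathrm U_a\times\mathrm U_{N-a})$ | $\left\lvert\binom Na_{-q}\right\rvert$ |
| ramified, $N=2m+1$ | $\mathrm{SO}_{2i+1}\times\mathrm{Sp}_{2m-2i}$ | $\binom mi_{q^2}$ |
| ramified, $N=2m$ | $\mathrm{SO}^{\pm}_{2i}\times\mathrm{Sp}_{2m-2i}$ | $\binom mi_{q^2}(q^i\pm1)$, or $1$ if $i=0$ |

In particular, every $e_v$ is a positive integer. Lemma 2.1 now gives the key identity
$$\frac1{R_N}=k_0\cdots k_n\cdot[\mu(E):\det\Gamma]\cdot[\Lambda:\Gamma\cap\mathrm{SU}(V)]\cdot\prod_ve_v . \tag{3}$$
So $1/R_N$ is an integer.

**Proposition 5.2.** *If $N\ge7$ and $1/R_N\in\mathbb Z$, then $E=\mathbb Q(\sqrt{-3})$ and $N\le8$.*

*Proof.* We first use only $R_N\le1$. Put $c=\gamma_2\cdots\gamma_7>6.9\cdot10^{-15}$. The Euler products give $Z_j(j)>1$ and $Z_j(j)Z_{j+1}(j+1)>1$ for even $j$. They also give $Z_j(j)>0.99^d$ for all $j\ge9$. Since $D_E\ge D_F^2$, formula (2) yields
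$$wR_7>D_E^{27/2}D_F^{-3}c^d\ge D_E^{12}c^d. \tag{4}$$

*The case $F=\mathbb Q$.* Here
$$\ell_8,\ \ell_{10},\ \ell_{12},\ \ell_{14},\ \ell_{16}=\tfrac1{480},\ \tfrac1{264},\ \tfrac{691}{65520},\ \tfrac1{24},\ \tfrac{3617}{16320},$$
and $\ell_j>1$ for $j\ge17$. By (2) and $D_E\ge3$, the numbers $\ell_9,\ell_{11},\ell_{13},\ell_{15},\ell_{17}$ exceed $29$, $600$, $18000$, $7\cdot10^5$, $4\cdot10^7$ respectively. By (4), $R_7>3\cdot10^{-9}$. Multiplying these bounds gives $R_N>1$ for $N\ge17$. So $N\le16$.

If $D_E\ge4$, then (2) gives $\ell_j>264$ for all odd $j\ge9$. Hence $R_N\ge R_7/480$ for all $N\ge7$. If $D_E\ge19$, then $w=2$ and (4) gives $R_7>600$. Therefore $D_E\in\{3,4,7,8,11,15\}$.

*The case $d\ge2$.* We use the discriminant bounds recorded in [PY, 3.1]:

- $D_F^{1/d}\ge\sqrt5$ for all $d\ge2$;
- $D_E\ge9747$ if $d=3$;
- $D_F^{1/d}>5.18$ if $d\ge4$.

The first bound and (2) give $\ell_8>0.86^d$, and $\ell_j>(2.4\cdot3^{j-9})^d$ for $j\ge9$. So for all $N\ge7$,
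$$wR_N>(0.86\,c)^dD_E^{12}. \tag{5}$$

If $d\ge3$, then $D_E^{1/2d}>4.6$, so $wR_N>47^d$. But $w\le2\varphi(w)^2\le8d^2$, which forces $R_N>1$. So $d=2$ and $w\le12$, and (5) gives $D_E<300$.

By the tables of quartic fields, the quartic CM fields with $D_E<300$ are $\mathbb Q(\zeta_5)$, $\mathbb Q(\zeta_{12})$, $\mathbb Q(\sqrt5,\sqrt{-3})$ and $\mathbb Q(\zeta_8)$. Their discriminants are 125, 144, 225 and 256. For these fields $R_8>4\cdot10^{-5}$ and $\ell_{17}>10^8$, so again $N\le16$.

*Numerators.* Each remaining field is abelian and unramified at all primes above 11. Thus $Z_j(1-j)$ is a product of numbers
$$-\frac{f^{j-1}}j\sum_{a=1}^f\psi(a)B_j(a/f),$$
where $\psi$ is a Dirichlet character of conductor $f$ and $B_j$ is the Bernoulli polynomial. For $j\le16$, the von Staudt–Clausen theorem shows that these numbers are integral at every prime $p\ge19$. So if such a prime divides the numerator of one $\ell_j$ with $j\le N$, it divides the numerator of $R_N$. This contradicts $1/R_N\in\mathbb Z$.

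The same formula gives the following values.

| field | $j$ | $\lvert Z_j(1-j)\rvert$ | $p$ |
|---|---|---|---|
| $E=\mathbb Q(\sqrt{-1})$ | 7 | $61/2$ | 61 |
| $E=\mathbb Q(\sqrt{-7})$ | 7 | $1168$ | 73 |
| $E=\mathbb Q(\sqrt{-2})$ | 5 | $57$ | 19 |
| $E=\mathbb Q(\sqrt{-11})$ | 7 | $21726$ | 71 |
| $E=\mathbb Q(\sqrt{-15})$ | 5 | $992$ | 31 |
| $F=\mathbb Q(\sqrt5)$ | 6 | $67/630$ | 67 |
| $F=\mathbb Q(\sqrt3)$ | 4 | $23/60$ | 23 |
| $F=\mathbb Q(\sqrt2)$ | 6 | $361/252$ | 19 |
| $E=\mathbb Q(\sqrt{-3})$ | 9 | $1618/27$ | 809 |

This excludes everything except $E=\mathbb Q(\sqrt{-3})$ with $N\le8$. ∎

This proves the bound $n\le7$ in Theorem B.

## 6. Dimensions six and seven

Let $N\in\{7,8\}$, so that $E=\mathbb Q(\sqrt{-3})$. Then
$$\ell_2,\dots,\ell_8=\tfrac1{24},\ \tfrac19,\ \tfrac1{240},\ \tfrac13,\ \tfrac1{504},\ \tfrac73,\ \tfrac1{480},$$
and therefore
$$1/R_7=6^7\cdot720,\qquad 1/R_8=6^8\cdot720\cdot80. \tag{6}$$
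By (3), **no $e_v$ has a prime factor greater than 5.**

### Choice of lattice

Choose $L$ maximal among the $\Gamma$-invariant lattices with $h(L,L)\subset\mathcal E$. Let $L^\sharp$ be its Hermitian dual. By maximality, $L^\sharp/L$ has no nonzero $\Gamma$-invariant totally isotropic submodule.

Let $T$ be the $\pi$-primary part of $L^\sharp/L$, for a prime $\pi$ of $\mathcal E$. If $\pi$ is split, then $T$ is totally isotropic, so $T=0$. If $\pi$ is not split and $T$ has exponent $\pi^k$ with $k\ge2$, then $\pi^{k-1}T$ is totally isotropic. So $\pi T=0$.

Thus $L_p$ is unimodular at split primes $p$. At a non-split prime it is the orthogonal sum of a unimodular lattice, of rank $a_p$ say, and a $\pi$-modular lattice. The group $\mathrm{SU}(L_p)$ is then a parahoric, and we take it as $P_p$. Its reductive quotient is $\mathrm S(\mathrm U_{a_p}\times\mathrm U_{N-a_p})$ for inert $p$, and $\mathrm{SO}_{a_3}\times\mathrm{Sp}_{N-a_3}$ for $p=3$. So the formulas in the table apply.

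### Inert primes

If $0<a_p<N$, then $e_p$ is divisible by the value of the $N$-th cyclotomic polynomial at $-p$. This value has a prime factor greater than 5. For $N=7$, the polynomial has no root modulo 2, 3 or 5. For $N=8$, the value $p^4+1$ exceeds 2 and is not divisible by 3, 4 or 5.

Hence $a_p\in\{0,N\}$. Dividing $h$ by the inert primes with $a_p=0$, we may assume that $L$ is unimodular away from 3.

### The prime 3

For $N=7$, we have $\binom3i_9=91$ when $i=1,2$. So $a_3\in\{1,7\}$. For $N=8$, the number $\binom4i_9$ is divisible by 82 when $i=1,2,3$. So $a_3\in\{0,8\}$.

If $a_3=N$, then $L$ is unimodular. An indefinite unimodular Eisenstein lattice is determined by its signature [Al, Theorem 7.1]. So $L\cong I_n$, and $\Gamma$ is conjugate into $\Gamma_n$.

It remains to exclude the other two cases. A $\theta$-modular lattice has Gram matrix $\theta S$, where $S$ is skew-Hermitian and invertible. Modulo $\theta$, the matrix $S$ is alternating over $\mathbb F_3$, so its determinant is a nonzero square:
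$$\det S\equiv1\pmod\theta. \tag{7}$$

*The case $N=8$, $a_3=0$.* The signature gives $\det L=-3^4=-\theta^8$. Then $\det S=-1$, contradicting (7).

*The case $N=7$, $a_3=1$.* Now $\det L=-27=\theta^6$. By (7), the unimodular part of $L_3$ is $\langle u\rangle$ with $u\equiv1\pmod3$. So $L_3$ represents 1. Every other $L_p$ also represents 1, and so does $V$. By Witt's theorem, $\mathrm{SU}(V_p)$ is transitive on vectors of norm 1. Strong approximation for $\mathrm{SU}(V)$ therefore gives $r\in L$ with $h(r,r)=1$.

The reduction of $h$ modulo $\theta$ has rank one, so $h(r,\gamma r)\ne0$ for every $\gamma\in\Gamma$. By the argument for $(*)$, distinct $\Gamma$-translates of $r^\perp$ do not meet inside $\mathcal C_6$.

The closure of the image of $r^\perp$ in $\operatorname{Spec}M(\Gamma)=\mathbb A^7$ is a $\mathbb C^*$-invariant hypersurface. So it is the zero set of a modular form $f$ of positive weight. Divide $f$ by the highest possible power of $h(z,r)$ and restrict to $r^\perp$. The result is a modular form of positive weight for the arithmetic lattice $\Gamma_r\subset\mathrm U(5,1)$. It has no zero on $r^\perp\cap\mathcal C_6$, because the other translates miss this set. But its zero set in $\operatorname{Spec}M(\Gamma_r)$ has dimension 5, which contradicts (1).

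This completes the proof of Theorem B. ∎

**Remark.** The volume formula gives an independent check on Theorem A. For $I_6$ every $e_p$ is 1. For $I_7$ the reductive quotient at 3 is $\mathrm{SO}_8^-$, so $e_3=80$. In both cases the two indices in (3) equal 1. So (3) and (6) require the products of the weights to be $6^7\cdot720$ and $6^8\cdot720$. These are the products of the weights in Theorem A.

## 7. The corollaries

*Proof of Corollary C.* By Theorem B we may fix $n$. Let $Z$ be the group of scalars in $\Gamma$. Its order divides every $k_i$, so
$$|\chi(\Gamma/Z)|=(n+1)\,|Z|\big/\textstyle\prod k_i\le n+1 .$$
By H.-C. Wang's theorem [W], $\mathrm{PU}(n,1)$ has only finitely many conjugacy classes of lattices of bounded covolume. So there are finitely many possibilities for $\Gamma/Z$.

Fix one of them. Let $\Gamma^*$ be generated by all reflections of $\mathrm U(n,1)$ whose images lie in $\Gamma/Z$. It contains $\Gamma$ by Lemma 2.1. The proof of Lemma 5.1 gives $\det\Gamma^*\subset\mu(E)$, so the scalar subgroup $Z^*$ of $\Gamma^*$ is finite. Thus $\Gamma$ has index at most $|Z^*|$ in the finitely generated group $\Gamma^*$. This leaves finitely many possibilities. ∎

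*Proof of Corollary D.* By [MOT], $\mathcal M_{r,a}$ is a Zariski open subset of the ball quotient by the full unitary group of an Eisenstein lattice $T$. This lattice is the orthogonal complement of the invariant part of the K3 lattice. Over $\mathbb Z$ it is even of signature $(2,20-r)$, and $\omega$ acts trivially on its discriminant group $T'/T\cong(\mathbb Z/3)^a$.

For $(r,a)=(8,7)$ and $(10,6)$, the $\mathcal E$-rank of $T$ equals $a$. Hence $T'=\theta^{-1}T$. This says that the Hermitian form with $h(x,x)=-(x,x)/2$ is unimodular. By [Al, Theorem 7.1], $T$ is $I_6$ or $I_5$ respectively. By Theorem A, the two moduli spaces are open in $\mathbb P(1,2,2,3,3,4,5)$ and $\mathbb P(1,2,3,3,4,5)$, which are rational. ∎
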